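# Approximating Lyapunov exponents and *p*-radii in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** The moments of a long product of independent random matrices grow at a rate called the $p$-radius, and its typical size grows at a rate given by the top Lyapunov exponent. We give polynomial-time approximation algorithms for both, with the dimension part of the input and with no positivity, irreducibility or spectral gap assumption. For each fixed $p>0$, we obtain a fully polynomial randomised approximation scheme for the $p$-radius of an arbitrary finite set of rational matrices. For a uniformly random product of invertible rational matrices, we approximate the Lyapunov exponent to within $\pm\varepsilon$ in time polynomial in the input length and $1/\varepsilon$. Without invertibility, no algorithm can do this in any amount of time. Our starting point is the method by which Dell and Lapinskas reduce approximate counting to decision: set aside a small core of heavy items, and halve the rest at random.

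We also prove that the finite-time Lyapunov exponents of invertible matrices converge at a uniform polynomial rate. It follows that the Lyapunov exponents of finitely supported distributions are locally uniformly log-Hölder continuous in every dimension. For such distributions, this makes the continuity theorem of Avila, Eskin and Viana quantitative.

## 1 Introduction

The powers of a single matrix grow at a rate that is easy to compute, namely its spectral radius. Random products of two matrices are much less tractable. Even for the pair of $2\times2$ matrices behind the random Fibonacci sequence, finding the growth rate $1.13198824\ldots$ took a computer-assisted argument designed for that pair [26].

A *system* consists of real $d\times d$ matrices $A_1,\dots,A_m$ and positive probabilities $\mu_1,\dots,\mu_m$ summing to one. Let $X_1,X_2,\dots$ be independent, each equal to $A_i$ with probability $\mu_i$, and let $S_n=X_n\cdots X_1$. For $p>0$, the *$p$-radius* and the *top Lyapunov exponent* of the system are
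$$\rho_p=\lim_{n\to\infty}\big(\mathbb E\|S_n\|^p\big)^{1/(pn)}\qquad\text{and}\qquad\lambda=\lim_{n\to\infty}\tfrac1n\,\mathbb E\ln\|S_n\|.$$
The $p$-radius was introduced by Jia [11] and Wang [27] to measure the regularity of wavelets, and it also determines the moment stability of randomly switched linear systems. The Lyapunov exponent goes back to Furstenberg and Kesten [10]. Kingman [16] regarded the calculation of limits such as $\lambda$ as the foremost unsolved problem of subadditive ergodic theory.

We ask whether these numbers can be approximated in polynomial time. There are two obstacles. The moment $\mathbb E\|S_n\|^p$ may be dominated by exponentially rare products, so sampling does not estimate it. Sampling does estimate $\mathbb E\ln\|S_n\|$, but one must then know how large to take $n$.

Dell and Lapinskas [7] face a version of the first obstacle when they count the edges of a bipartite graph with a decision oracle. Deleting half of the vertices on one side roughly halves the count, unless a few vertices carry much of it. They use the oracle to find a *core* containing these vertices, account for the core separately, and halve the balanced remainder. We carry this idea over to matrix products. It gives our algorithm for $\rho_p$, and the same cores supply one step in our analysis of $\lambda$.

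### 1.1 Approximating the *p*-radius

When $p$ is an even integer, $\rho_p^p$ is the spectral radius of $\sum_i\mu_iA_i^{\otimes p}$ (see Protasov [22]). For other $p$, Jungers and Protasov [12] raised the question of how efficiently $\rho_p$ can be computed, and gave convergent bounds that are most useful for nonnegative matrices. Morris [19] proved an inequality that makes $\rho_p$ computable for all systems, by summing over all products of a suitable length. He later gave a rapidly convergent method for positive and dominated matrices [20]. To our knowledge, no algorithm polynomial in both $d$ and $1/\varepsilon$ was known for general matrices, even for $p=1$.

**Theorem 1.** *Given a rational system and rationals $p>0$ and $0<\varepsilon<1$, a randomised algorithm can find a number in $(1\pm\varepsilon)\rho_p$ with probability at least $2/3$, in time polynomial in the input length, $1/\varepsilon$, $1/p$ and $(2d)^p$.*

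We prove this in Section 3. It gives a fully polynomial randomised approximation scheme (FPRAS) for every fixed $p>0$. The dependence on $p$ cannot be made polynomial unless $\mathrm{NP}=\mathrm{RP}$, since for large $p$ the $p$-radius approximates the joint spectral radius [12, 25].

### 1.2 Approximating the Lyapunov exponent

Tsitsiklis and Blondel [25] showed that no algorithm approximates $\lambda$ for all integer systems. Their reduction uses singular matrices, and so says nothing about the invertible case, which is the setting of the classical theory. Pollicott [21] gave a fast algorithm for positive matrices of fixed dimension, and Protasov and Jungers [23] gave bounds based on convex optimisation. We know of no earlier polynomial bound for general invertible matrices.

**Theorem 2.** *Given a rational system of invertible matrices and a rational $0<\varepsilon<1$, a randomised algorithm can find a number in $\lambda\pm\varepsilon$ with probability at least $2/3$, in time polynomial in the input length, $1/\varepsilon$ and $1/\min_i\mu_i$.*

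For uniformly chosen matrices this is an FPRAS for the growth rate $e^\lambda$. The algorithm is plain simulation, and the work lies in showing that short products suffice. For $\kappa\ge0$ and $0<\alpha\le\frac12$, call a system *$(\kappa,\alpha)$-bounded* if $\|A_i\|,\|A_i^{-1}\|\le e^\kappa$ and $\mu_i\ge\alpha$ for all $i$. Throughout, we write
$$C=d^7\big(\kappa+\ln(d/\alpha)\big)/\sqrt\alpha .$$

**Theorem 3.** *For every $(\kappa,\alpha)$-bounded system and every $n\ge1$,*
$$\lambda\le\tfrac1n\,\mathbb E\ln\|S_n\|\le\lambda+O\big(Cn^{-1/3}\big),$$
*where the implied constant is absolute.*

We prove this in Section 4. The exponent $1/3$ cannot be raised above $1/2$, as the uniform distribution on $\mathrm{diag}(2,\frac12)$ and its inverse shows. Some dependence on $\alpha$ is also necessary. In an example of Kifer [15], one takes a quarter turn with probability $\alpha$ and $\mathrm{diag}(2,\frac12)$ otherwise. Then $\lambda=0$, yet typically $\|S_n\|=2^n$ for $n\ll1/\alpha$. We do not know whether a different algorithm could avoid the factor $1/\min_i\mu_i$ in Theorem 2.

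### 1.3 A corollary on continuity

Le Page [17] proved that $\lambda$ is Hölder continuous under strong irreducibility and contraction hypotheses. Without such hypotheses, continuity was proved by Bocker-Neto and Viana [6] for $d=2$, and by Avila, Eskin and Viana [2] for all $d$. Tall and Viana [24] obtained a pointwise log-Hölder modulus for $d=2$, and Duarte, Klein and Santos [8] showed that Hölder continuity can fail. We obtain a modulus that is uniform and holds in every dimension.

**Theorem 4.** *Let $(A_i,\mu_i)_{i\le m}$ and $(A'_i,\mu'_i)_{i\le m}$ be $(\kappa,\alpha)$-bounded systems, and let $0<\delta\le\frac12$. Suppose that $\max_i\|A_i-A_i'\|\le\delta$ and $\sum_i|\mu_i-\mu'_i|\le\delta$. Then*
$$|\lambda-\lambda'|=O_{d,\kappa,\alpha}\big(1/\sqrt{\ln(1/\delta)}\big).$$
*The same bound holds for each of the lower Lyapunov exponents.*

Our proof does not use [2]. That paper treats all compactly supported distributions, whereas we treat only finite support.

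### 1.4 Techniques

*The $p$-radius.* To decide whether some product of length $n$ is nonzero, it is enough to keep a basis for the products of each length. To estimate $\mathbb E\|S_n\|^p$, we keep a weighted list of products instead. Whenever the list grows, we remove several well-conditioned bases from it in succession, and these form the core. Every other item is dominated by each of these bases, so it carries a small share of the total whatever the later factors are. The remainder is therefore balanced in the sense of [7], and we can halve it with little variance. An inequality of Bochi [5] and Morris [19] then tells us how large $n$ must be.

Thinning a list of partial solutions after every step is a familiar device. It appears in the FPRAS for #NFA [1], and for $p=1$ our estimator is related in spirit to the domain reduction of Bhattacharyya, Cormode, Fu and Meel [4] for total variation distance.

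*The Lyapunov exponent.* Suppose that $\mathbb E\ln\|S_n\|$ is much larger than $bn$. We want to deduce that $\lambda$ is not much smaller than $b$. We follow a single vector, and restart the analysis whenever its growth falls a fixed amount behind rate $b$. Each restart has bounded cost, so it suffices to show that from *every* starting vector the expected time to a restart is long.

Long runs come from *records*, which are finite versions of the good times of Karlsson and Margulis [14]. A vector that is stretched almost maximally by a record keeps up rate $b$ throughout that record. The difficulty is that a vector near an almost invariant subspace may be stretched well by hardly any record.

We remove this difficulty by changing the norm. Taking a core of the records yields a quadratic form $R$ such that any vector on which $R$ is large is stretched well by many records. From $R$ we build a norm in which every vector soon moves to a place where $R$ is large. The records depend on the norm in turn, and we close the loop with a fixed-point theorem.

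## 2 Preliminaries

### 2.1 Notation

We write $\|\cdot\|$ for the Euclidean norm and its operator norm, $\|\cdot\|_F$ for the Frobenius norm, and $\operatorname{cond}(T)=\|T\|\|T^{-1}\|$. The base-2 logarithm is $\lg$. A *form* is a positive semidefinite matrix $R$. We write $R(x)=x^{\mathsf T}Rx$, and $R\preceq R'$ if $R(x)\le R'(x)$ for all $x$. A positive definite form $Q$ defines the norm $\|x\|_Q=Q(x)^{1/2}$ and the corresponding operator norm $\|B\|_Q$.

For a word $w=i_1\cdots i_t$ over $\{1,\dots,m\}$, let $A_w=A_{i_t}\cdots A_{i_1}$. The *weight* of $w$ is $\mu_{i_1}\cdots\mu_{i_t}$. Rational inputs are given in binary. Our algorithms use exact arithmetic, except for final powers and logarithms, which are evaluated to polynomially many digits.

### 2.2 Probability theory and fixed points

Besides Chebyshev's inequality, we use two standard probabilistic facts. The first combines the Furstenberg–Kesten theorem [10] with subadditivity. The second is the strong law for bounded martingale differences.

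**Lemma 5.**

(i) *For a system of invertible matrices and any operator norm, $\frac1n\ln\|S_n\|\to\lambda$ almost surely, and $\lambda=\inf_n\frac1n\mathbb E\ln\|S_n\|$.*

(ii) *Let $\tau_1,\tau_2,\dots$ be uniformly bounded random variables, each with mean at least $a$ conditioned on its predecessors. Then $\liminf_j(\tau_1+\dots+\tau_j)/j\ge a$ almost surely.* ∎

By (i), $\lambda$ is an infimum of continuous functions of the system, so it is upper semicontinuous. We also need Kakutani's theorem [13].

**Lemma 6.** *Let $\Delta$ be a nonempty compact convex subset of a Euclidean space. Suppose that $\Gamma$ assigns a nonempty convex set $\Gamma(R)\subseteq\Delta$ to each $R\in\Delta$, and that $\Gamma$ has closed graph. Then $R\in\Gamma(R)$ for some $R$.* ∎

### 2.3 Linear algebra

We build our cores from the barycentric spanners of Awerbuch and Kleinberg [3].

**Definition 7.** A *spanner* of a finite list of vectors in $\mathbb R^r$ is a sublist of at most $r$ vectors, such that every vector in the list is a linear combination of them with coefficients in $[-2,2]$. A *$q$-core* is the union of $q$ disjoint sublists, each a spanner of what is left after removing the earlier ones.

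**Lemma 8.** *Every list has a $q$-core, and for rational vectors one can be found in time polynomial in $q$ and the input length. If $v$ lies outside the core and $|\cdot|$ is any seminorm, then each of the $q$ spanners $W$ satisfies $|v|\le2r\max_{v'\in W}|v'|$, where an empty maximum is zero.*

*Proof.* Start with any basis of the list. While some vector has a coefficient of absolute value greater than 2, exchange it for the corresponding basis vector. Each exchange more than doubles the volume spanned by the basis. The process therefore ends with a spanner, after polynomially many exchanges if the input is rational. Repeating it $q$ times gives a core. The last claim is the triangle inequality. ∎

The next lemma replaces an arbitrary change of basis by a moderately conditioned one. The argument is that of Bochi [5].

**Lemma 9.** *For every invertible $T$ and every $H\ge1$, there is a matrix $U$ with $\operatorname{cond}(U)\le H^{d-1}$ such that every $B$ satisfies*
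$$\|UBU^{-1}\|_F\le\|TBT^{-1}\|_F+\|B\|_F/H.$$

*Proof.* By the singular value decomposition, we may assume that $T=\mathrm{diag}(t_1,\dots,t_d)$ with $t_1\ge\dots\ge t_d>0$. Let $U$ be diagonal with positive entries satisfying $u_i/u_{i+1}=\min\{t_i/t_{i+1},H\}$. If $i\le j$, then $u_i/u_j\le t_i/t_j$. If $i>j$, then $u_i/u_j$ either equals $t_i/t_j$ or is at most $1/H$. In all cases $|B_{ij}|u_i/u_j\le|B_{ij}|t_i/t_j+|B_{ij}|/H$, which gives the claim. ∎

## 3 From spanners to the *p*-radius

In this section the matrices may be singular. Let $Z_n=\mathbb E\|S_n\|_F^p$ and $z=\rho_p^p$. Since $Z_{a+b}\le Z_aZ_b$, we have $z^n\le Z_n\le Z_1^n$.

### 3.1 Halving outside a core

Let $h=\lceil\lg m\rceil+1$ and $q=64nh(2d)^{2\lceil p\rceil}$. An *item* is a pair $(B,\omega)$ of a matrix and a positive weight. Its *vector* is $\sigma B\in\mathbb R^{d^2}$, where $\sigma=2^{\lfloor\lfloor\lg\omega\rfloor/p\rfloor}$. This rational scaling factor satisfies $\sigma^p\le\omega\le2^{p+1}\sigma^p$.

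**Algorithm `Moment`.** *The input is a rational system, an exponent $p$ and a length $n$. The output is an estimate of $Z_n$.*

1. Start with the single item $(I,1)$.
2. Repeat $n$ times:
   - (a) *(Extend)* Replace each item $(B,\omega)$ by the $m$ items $(A_iB,\mu_i\omega)$.
   - (b) Repeat $h$ times:
     - *(Protect the heavy items)* Compute a $q$-core of the items' vectors.
     - *(Halve the rest)* Pair up the items outside the core, leaving at most one unpaired. Independently in each pair, delete one item at random and double the weight of the other.
3. Return $\sum\omega\|B\|_F^p$, summed over the remaining items.

**Lemma 10.** *`Moment` runs in time polynomial in the input length, $n$, $1/p$ and $(2d)^p$. With probability at least $3/4$, its output lies in $[\frac12Z_n,\frac32Z_n]$.*

*Proof.* A halving step turns $s$ items into at most $(s+d^2q+1)/2$ items. Since $2^h\ge2m$, it follows by induction that at most $2d^2q+2$ items remain after each pass through Step 2. All matrices, weights and scaling factors have polynomial bit length, so Lemma 8 gives the running time.

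After $t$ extensions, define the *value* of an item $(B,\omega)$ to be $\omega\,\mathbb E\|S_{n-t}B\|_F^p$, and let $V$ be the total value of the list. Initially $V=Z_n$, at the end $V$ is the output, and Step 2(a) leaves $V$ unchanged.

Consider a halving step and an item outside the core. Apply Lemma 8 with the seminorm $B\mapsto\|S_{n-t}B\|_F$, raise to the power $p$, bound the maximum by a sum, and take expectations. This shows that the value of the item is at most $2^{p+1}(2d^2)^p=2(2d)^{2p}$ times the total value of any one spanner. The $q$ spanners are disjoint, so the item has value at most $\xi V$, where $\xi=1/(32nh)$.

A pair with values $a$ and $a'$ changes $V$ by $\pm(a-a')$, with a uniformly random sign. The step therefore preserves $V$ in expectation, and its conditional variance is at most $\sum(a^2+a'^2)\le\xi V^2$. There are $nh$ halving steps, so the output has mean $Z_n$ and variance at most $((1+\xi)^{nh}-1)Z_n^2\le Z_n^2/16$. Chebyshev's inequality completes the proof. ∎

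### 3.2 Choosing the length

The following is a variant of Morris's inequality [19]. We include a proof to make the constant explicit.

**Lemma 11.** *Let $K=(2d)^{p+1}$. For all $k\ge1$ and $j\ge d$, we have $Z_{jk}\le K^jZ_k^{d-1}z^{k(j-d+1)}$.*

*Proof.* Fix $r>z$, and let $N(x)=\sum_{t\ge0}r^{-t}\,\mathbb E\|S_tx\|^p$. This function is continuous and satisfies
$$N(cx)=|c|^pN(x),\qquad N(x)\ge\|x\|^p,\qquad\mathbb EN(S_kx)\le r^kN(x).$$
Choose $e_1,\dots,e_d$ in the compact set $\{N\le1\}$ to maximise $|\det(e_1,\dots,e_d)|$, and let $T$ be the inverse of the matrix with these columns. Cramer's rule gives $\|Tx\|_\infty^p\le N(x)$ for all $x$. Hence
$$\mathbb E\|TS_kT^{-1}\|_F^p\le d^p\sum_i\mathbb EN(S_ke_i)\le d^{p+1}r^k.$$
Lemma 9 with $H^p=\max\{1,Z_k/r^k\}$ now gives a matrix $U$ with $\mathbb E\|US_kU^{-1}\|_F^p\le2^p(d^{p+1}+1)r^k\le Kr^k$. Splitting $S_{jk}$ into $j$ independent blocks, we obtain
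$$Z_{jk}\le H^{p(d-1)}(Kr^k)^j=K^j\max\{r^k,Z_k\}^{d-1}r^{k(j-d+1)}.$$
Let $r$ decrease to $z$, and recall that $z^k\le Z_k$. ∎

**Theorem 1 (restated).** *A number in $(1\pm\varepsilon)\rho_p$ can be found with probability at least $2/3$, in time polynomial in the input length, $1/\varepsilon$, $1/p$ and $(2d)^p$.*

*Proof.* Suppose first that $Z_d>0$. Then some product of length $d$ has a nonzero entry, and both this entry and the weight of the word are rationals of polynomial bit length. Lemma 11 with $k=1$ and $j=d$ gives $Z_1/z\le K^dZ_1^d/Z_d$. We can therefore read off from the input a polynomially bounded number $G$ with $\ln(Z_1/z)\le G$.

Take integers $k\ge8\ln K/(p\varepsilon)$ and $j\ge\max\{d,8dG/(p\varepsilon)\}$ of polynomial size, and let $n=jk$. By Lemma 11 and the bound $Z_k\le Z_1^k$,
$$0\le\frac{\ln Z_n}{pn}-\ln\rho_p\le\frac{\ln K}{pk}+\frac{dG}{pj}\le\frac\varepsilon4.$$
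We run `Moment` and return its output raised to the power $1/(pn)$. Since $2^{1/(pn)}\le e^{\varepsilon/8}$, Lemma 10 shows that the result is within a factor $e^{3\varepsilon/8}$ of $\rho_p$ with probability at least $3/4$.

If instead $Z_d=0$, then all products of length $n\ge d$ vanish, and the same algorithm correctly returns zero. ∎

## 4 Convergence to the Lyapunov exponent

We now prove Theorem 3. Fix a $(\kappa,\alpha)$-bounded system. Up to and including Lemma 17, we assume that its probabilities are rational and that it is *irreducible*, meaning that no subspace other than $0$ and $\mathbb R^d$ is invariant under every $A_i$. None of our bounds will depend on these assumptions, so we can remove them afterwards by taking a limit. We use the parameters
$$D=d^2,\qquad\beta=\frac{e^{-2\kappa}}{4D},\qquad\ell=d\ln\frac1{\alpha\beta},\qquad M=\Big\lceil\frac{10^4d^8}{\alpha}\Big\rceil,\qquad L=24d\ell M.$$
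Note that $|\lambda|\le\kappa\le\ell/2$ and $\ell\ge\ln(4D)$.

### 4.1 The norm generated by a form

Define the linear map $\mathcal L(R)=\beta\sum_i\mu_iA_i^{\mathsf T}RA_i$ on $d\times d$ matrices. It preserves the order $\preceq$, and its eigenvalues have modulus at most $1/(4D)$. For a form $R$, let
$$\widehat R=\sum_{j\ge0}\mathcal L^j(R),\qquad\text{so that}\qquad\widehat R(x)=\sum_{j\ge0}\beta^j\,\mathbb E R(S_jx).$$
Thus $\widehat R$ measures how visible a vector can become to $R$ in the near future.

**Lemma 12.** *Let $R$ be a nonzero form, and let $Q=\widehat R$. Then:*

(i) *$R\preceq Q$ and $\mathcal L(Q)\preceq Q$;*

(ii) *$Q\preceq2\sum_{j<D}\mathcal L^j(R)$;*

(iii) *$Q$ is positive definite, and $\|A_i\|_Q,\|A_i^{-1}\|_Q\le e^\ell$ for all $i$.*

*Proof.* Part (i) holds because $Q=R+\mathcal L(Q)$.

By the Cayley–Hamilton theorem, $\mathcal L^D=\sum_{j<D}c_j\mathcal L^j$ for reals $c_j$ with $\sum_j|c_j|\le(1+\frac1{4D})^D-1<\frac12$. By (i), it follows that $\mathcal L^D(Q)\preceq\sum_j|c_j|\mathcal L^j(Q)\preceq\frac12Q$. Since $Q=\sum_{j<D}\mathcal L^j(R)+\mathcal L^D(Q)$, this proves (ii).

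By (i), we have $Q(A_ix)\le Q(x)/(\alpha\beta)$. The kernel of $Q$ is therefore a proper invariant subspace, so it is zero, and $\|A_i\|_Q\le(\alpha\beta)^{-1/2}\le e^\ell$. Finally,
$$\|A_i^{-1}\|_Q\le\|A_i\|_Q^{d-1}/|\det A_i|\le(\alpha\beta)^{-d/2}e^{d\kappa}\le e^\ell.\qquad∎$$

### 4.2 From one witness to many

Lemma 12(ii) implies that every vector $x$ is moved by *some* short word to a place where $R$ is not too small relative to $\widehat R(x)$. That word may have exponentially small weight. We next show that a random word succeeds with probability $\Omega(1/d)$.

For intuition, consider the exact version of this claim. Suppose that a nearly stationary distribution puts almost all its mass on a proper subspace. Choose a subspace that maximises its mass minus a strictly concave function of its dimension. Its translates are nearly optimal too. If one of them were different from it, then their sum or their intersection would do better. So the subspace is invariant. This reasoning is modelled on Furstenberg's analysis of stationary measures [9] and on the concavity method of Lovász and Simonovits [18]. To make it quantitative, we replace subspaces by forms and dimension by the logarithm of the determinant.

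**Lemma 13.** *Let $R$ be a nonzero form, and let $Q=\widehat R$. For every $x\ne0$, there is an integer $0\le k<M$ with*
$$\mathbb P\big(R(S_kx)>e^{-L}Q(x)\big)\ge\frac1{8d}.$$

*Proof.* The conclusions of Lemma 12 do not depend on coordinates, so we may assume that $Q=I$ and $\|x\|=1$. Let $J$ be uniform on $\{0,\dots,M-1\}$ and independent of the matrices, and let $Y=S_J^{\mathsf T}RS_J$. Then $Y\preceq e^{2\ell M}I$. For forms $P\succeq e^{-L}I$, define
$$\nu(P)=\mathbb P(Y\preceq P),\qquad u(P)=1+\frac{\ln\det P}{dL}\ge0,\qquad\Phi(P)=\nu(P)-\varphi(u(P)),$$
where $\varphi(u)=\frac12\ln(1+u)$. The function $\Phi$ is upper semicontinuous and has compact superlevel sets, so it has a maximiser $P$. Write $u=u(P)$. Since $\Phi(e^{2\ell M}I)>\frac12$, we have $\nu(P)>\frac12$ and $u<2$.

*Step 1: the translates of $P$ are nearly optimal.* Let $P_i=e^{2\ell}A_i^{-\mathsf T}PA_i^{-1}$ and $u_i=u(P_i)$. Then $P_i\succeq e^{-L}I$ and $u\le u_i\le u+4\ell/L$. Moreover, $A_i^{\mathsf T}YA_i\preceq P$ implies $Y\preceq P_i$. When $i$ is drawn from $\mu$, the form $A_i^{\mathsf T}YA_i$ is distributed as $Y$ with $J+1$ in place of $J$. Hence $\sum_i\mu_i\nu(P_i)\ge\nu(P)-1/M$. As $\varphi$ is $\frac12$-Lipschitz,
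$$\sum_i\mu_i\big(\Phi(P)-\Phi(P_i)\big)\le\frac1M+\frac{2\ell}L\le\frac{1.1}M.$$
Every summand is nonnegative, so $\Phi(P)-\Phi(P_i)\le1.1/(\alpha M)$ for each $i$.

*Step 2: $P$ is nearly invariant.* Fix $i$, and let
$$P^+=P+P_i,\qquad P^-=2\big(P^{-1}+P_i^{-1}\big)^{-1},\qquad u^\pm=u(P^\pm).$$
Both forms are at least $e^{-L}I$. If $Y$ lies below one of $P$ and $P_i$, then $Y\preceq P^+$. If it lies below both, then $Y\preceq P^-$, because $Y\preceq P$ is equivalent to $Y^{1/2}P^{-1}Y^{1/2}\preceq I$. Thus $\nu(P^+)+\nu(P^-)\ge\nu(P)+\nu(P_i)$. Since $\Phi(P^\pm)\le\Phi(P)$, Step 1 gives
$$\varphi(u)+\varphi(u_i)-\varphi(u^+)-\varphi(u^-)\le\frac{1.1}{\alpha M}.\tag{1}$$

Let $\bar u=(u^++u^-)/2$. The identity $\det P^+\det P^-=2^d\det P\det P_i$ gives $2\bar u=u+u_i+(\ln2)/L$, so $u\le\bar u\le u+0.11/M$. In particular $u^\pm\in[0,5]$, and on this interval $\varphi''\le-1/72$. Therefore
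$$\varphi(u^+)+\varphi(u^-)\le2\varphi(\bar u)-\frac{(u^+-\bar u)^2}{72}\le\varphi(u)+\varphi(u_i)+\frac{0.11}M-\frac{(u^+-\bar u)^2}{72}.$$
Together with (1), this yields $(u^+-\bar u)^2\le88/(\alpha M)$. Hence
$$u^+-u_i\le u^+-u\le\frac{10}{\sqrt{\alpha M}}\le\frac1{10d^4}.$$
The eigenvalues of $P_i^{-1}P^+$ are at least 1, and their product is $e^{dL(u^+-u_i)}$. So $P\preceq e^{L/(10d^3)}P_i$. In other words,
$$A_i^{\mathsf T}PA_i\preceq e^rP\quad\text{for all }i,\qquad\text{where }r=\frac L{10d^3}+2\ell.\tag{2}$$

*Step 3: $P$ is large in every direction.* By (2) and Lemma 12(ii), we have $\widehat P\preceq2De^{rD}P$. Since $\nu(P)>0$, some word $w$ of length less than $M$ satisfies $A_w^{\mathsf T}RA_w\preceq P\preceq\widehat P$. Lemma 12(iii), applied to $P$, then gives $R\preceq e^{2\ell M}\widehat P$. Using Lemma 12(ii) for $R$ and Lemma 12(i) for $P$, we obtain
$$I=\widehat R\preceq2De^{2\ell M}\widehat P\preceq4D^2e^{2\ell M+rD}P.$$
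Since $2\ell D+\ln(4D^2)\le\ell M$, it follows that
$$u\ge1-\frac1{10d}-\frac{3\ell M}L\ge1-\frac1{4d}.$$

*Step 4: comparison with a form that is small at $x$.* Let $P_x=2e^{-L}xx^{\mathsf T}+2e^{2\ell M}(I-xx^{\mathsf T})$. Then $u(P_x)\le1-\frac1d+\frac{3\ell M}L\le1-\frac3{4d}$. If $Y(x)\le e^{-L}$, then the inequality $Y(y+y')\le2Y(y)+2Y(y')$ shows that $Y\preceq P_x$. Since $\Phi(P_x)\le\Phi(P)$ and $\varphi'\ge\frac14$ on $[0,1]$, we conclude that
$$\mathbb P\big(Y(x)\le e^{-L}\big)\le\nu(P_x)\le1-\varphi\big(1-\tfrac1{4d}\big)+\varphi\big(1-\tfrac3{4d}\big)\le1-\frac1{8d}.$$
The lemma follows by fixing the best value of $J$. ∎

### 4.3 Choosing the form

In this subsection, fix an integer $n\ge1$ and a target rate $b$ with $|b|\le\ell$. For positive definite $Q$, let
$$\gamma(Q)=\frac{\mathbb E\ln\|S_n\|_Q-bn}{2\ell}.$$

**Definition 14.** A word $w$ of length between $1$ and $n$ is a *$Q$-record* if $\|A_w\|_Q\ge e^{b|w'|}\|A_{w''}\|_Q$ for every factorisation $w=w'w''$, where either factor may be empty.

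**Lemma 15.** *If $Q=\widehat R$ for a nonzero form $R$, then the $Q$-records have total weight at least $\gamma(Q)$.*

*Proof.* Let $W_t=\ln\|X_1X_2\cdots X_t\|_Q-bt$, with the factors in reverse order and $W_0=0$. The total weight of the records of length $t$ is the probability that $W_t=\max_{s\le t}W_s$. By Lemma 12(iii), each step increases $W_t$ by at most $2\ell$. So the number of times $t\in\{1,\dots,n\}$ at which $W_t$ equals its running maximum is at least $W_n/(2\ell)$. Now take expectations. ∎

Given a nonzero form $R$, the form $Q=\widehat R$ and a vector $y$, let $\theta(y)$ be the largest $t\in\{0,\dots,n\}$ such that
$$Q(S_sy)\ge e^{2bs}\,\frac{R(y)}{4d^3}\qquad\text{for all }1\le s\le t.$$
We use a core to choose $R$ so that this run is long in expectation for all $y$ at once.

**Lemma 16.** *There is a nonzero form $R$ such that $\mathbb E\,\theta(y)\ge\gamma(\widehat R)/(2d)$ for every $y$.*

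*Proof.* Let $\Delta$ be the set of forms of trace one. Let $R\in\Delta$ and $Q=\widehat R$. Define $\Gamma(R)$ to be the set of $R'\in\Delta$ with the following property: for every $y$, the $Q$-records $w$ that satisfy
$$R'(y)\le4d^2\operatorname{tr}(Q^{-1}R')\,\frac{Q(A_wy)}{\|A_w\|_Q^2}\tag{3}$$
have total weight at least $\gamma(Q)/(2d)$. We check the hypotheses of Lemma 6. If $\gamma(Q)\le0$, then $\Gamma(R)=\Delta$, so in the first two checks we may assume that $\gamma(Q)>0$.

*The set $\Gamma(R)$ is nonempty.* For each record $w$, a top singular vector of $A_w$ with respect to $Q$ gives a linear functional $f_w$ of dual $Q$-norm one such that $\|A_wy\|_Q\ge\|A_w\|_Q|f_w(y)|$ for all $y$. List these functionals with multiplicities proportional to the weights of their words, so that the length $s$ of the list is a multiple of $2d$. This is possible because the weights are rational.

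Take an $s/(2d)$-core of the list. It has at most $s/2$ members, so some functional $f$ lies outside it. By Lemma 8, for every $y$, each spanner contains an $f_w$ with $|f(y)|\le2d|f_w(y)|$. This inequality therefore holds for at least a $1/(2d)$ fraction of the list. Let $R'\in\Delta$ be proportional to $y\mapsto f(y)^2$. Then $R'(y)/\operatorname{tr}(Q^{-1}R')=f(y)^2$, so $R'\in\Gamma(R)$ by Lemma 15.

*The set $\Gamma(R)$ is convex.* Fix $y$, and sort the records in decreasing order of $Q(A_wy)/\|A_w\|_Q^2$. The requirement for $y$ is equivalent to (3) for the first record at which the cumulative weight reaches $\gamma(Q)/(2d)$. This is a single linear inequality in $R'$.

*The graph of $\Gamma$ is closed.* Suppose that $(R_j,R_j')\to(R,R')$ with $R'_j\in\Gamma(R_j)$, and fix $y$. There are finitely many words of length at most $n$, so along a subsequence the set of records satisfying (3) is constant. Both Definition 14 and (3) consist of weak inequalities between continuous functions of $(R,R')$, so these words still qualify in the limit. Since $\gamma(\widehat R)$ is continuous in $R$, their weight is still sufficient.

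By Lemma 6, there is a form $R\in\Gamma(R)$. Since $R\preceq Q$, we have $\operatorname{tr}(Q^{-1}R)\le d$. So if a record $w=w'w''$ satisfies (3) with $R'=R$, then
$$Q(A_{w'}y)\ge\frac{Q(A_wy)}{\|A_{w''}\|_Q^2}\ge e^{2b|w'|}\frac{Q(A_wy)}{\|A_w\|_Q^2}\ge e^{2b|w'|}\frac{R(y)}{4d^3}.$$
Thus $\theta(y)\ge|w|$ whenever the random sequence begins with $w$. Summing over these records gives $\mathbb E\,\theta(y)=\sum_{t=1}^n\mathbb P(\theta(y)\ge t)\ge\gamma(Q)/(2d)$. ∎

### 4.4 The overall argument

**Lemma 17.** *For every $n\ge1$, there is a positive definite $Q$ with $\mathbb E\ln\|S_n\|_Q\le n\lambda+16d\sqrt{\ell Ln}$.*

*Proof.* Let $\eta=8d\sqrt{\ell L/n}$, so that the claimed bound is $n(\lambda+2\eta)$. If $\eta>\ell/2$, then $Q=I$ works, because $\kappa\le\lambda+\ell$. Otherwise let $b=\lambda+\eta$, which satisfies $|b|\le\ell$. Take $R$ from Lemma 16, and write $Q=\widehat R$ and $\gamma=\gamma(Q)$. If $\gamma\le0$ we are done, so assume that $\gamma>0$.

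For $x\ne0$, let $\tau(x)$ be the first time $t\ge1$ at which either $t=n+M$ or
$$\|S_tx\|_Q<e^{bt-L}\|x\|_Q.\tag{4}$$
One step shrinks the $Q$-norm by a factor of at most $e^\ell$, so
$$\|S_{\tau(x)}x\|_Q\ge e^{b\tau(x)-L-2\ell}\|x\|_Q\ge e^{b\tau(x)-2L}\|x\|_Q.\tag{5}$$

We claim that $\mathbb E\,\tau(x)\ge\gamma/(16d^2)$. Take $k<M$ from Lemma 13. Since $2\ell M\le L$, inequality (4) cannot hold at any time $t\le k$. With probability at least $1/(8d)$, the vector $y=S_kx$ satisfies $R(y)>e^{-L}Q(x)$. Condition on any such outcome of $X_1,\dots,X_k$, and compute $\theta(y)$ from the later matrices. For $1\le s\le\theta(y)$, we have
$$\|S_{k+s}x\|_Q\ge\frac{e^{bs-L/2}}{2d^{3/2}}\|x\|_Q\ge e^{b(k+s)-L}\|x\|_Q,$$
because $\ell M+\ln(2d^{3/2})\le L/2$. Hence $\tau(x)\ge\theta(y)$, and the claim follows from Lemma 16.

Now fix $x\neq0$ and divide time into epochs, each obtained by applying the stopping rule $\tau$ to the current vector. Let $t_j$ be the end of the $j$th epoch. By (5),
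$$\ln\|S_{t_j}\|_Q\ge bt_j-2Lj.$$
By the claim and Lemma 5(ii), we have $\liminf_jt_j/j\ge\gamma/(16d^2)$ almost surely. Lemma 5(i) therefore gives $\lambda\ge b-32d^2L/\gamma$, that is, $\gamma\le32d^2L/\eta$. We conclude that
$$\mathbb E\ln\|S_n\|_Q=bn+2\ell\gamma\le n(\lambda+\eta)+64d^2\ell L/\eta=n(\lambda+2\eta).\qquad∎$$

The form $Q$ may be arbitrarily badly conditioned. We now repair this, and at the same time drop our temporary assumptions.

**Lemma 18.** *For every $(\kappa,\alpha)$-bounded system and every $n\ge1$, there is a matrix $U$ with*
$$\operatorname{cond}(U)\le e^{2\kappa(d-1)n}\qquad\text{and}\qquad\mathbb E\ln\|US_nU^{-1}\|\le n\lambda+O(C\sqrt n).$$

*Proof.* Suppose first that the system is irreducible and has rational probabilities. Take $Q$ from Lemma 17, and apply Lemma 9 with $T=Q^{1/2}$ and $H=e^{2\kappa n}$. We have
$$\|S_n\|/H\le e^{-\kappa n}\le|\det S_n|^{1/d}\le\|S_n\|_Q,$$
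so $\|US_nU^{-1}\|\le2\sqrt d\,\|S_n\|_Q$. The result follows because $16d\sqrt{\ell L}+\ln(2\sqrt d)=O(C)$.

In general, we may assume that $m\ge2$, by listing a lone matrix twice. The system is then a limit of irreducible systems with rational probabilities. Indeed, we can perturb $A_1$ to have distinct complex eigenvalues, and hence finitely many invariant subspaces, and then perturb $A_2$ to preserve none of the nontrivial ones. The parameters of the perturbed systems can be taken to converge to $\kappa$ and $\alpha$. Scale their matrices $U$ to have norm one. These have bounded condition numbers, so a subsequence converges to an invertible matrix. Both inequalities pass to the limit, the second by upper semicontinuity of $\lambda$. ∎

**Theorem 3 (restated).** *Every $(\kappa,\alpha)$-bounded system satisfies $\lambda\le\frac1n\mathbb E\ln\|S_n\|\le\lambda+O(Cn^{-1/3})$ for all $n\ge1$.*

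*Proof.* The lower bound is part of Lemma 5(i). For the upper bound, let $k=\lceil n^{2/3}\rceil$, and write $n=jk+r$ with $0\le r<k$. Take $U$ from Lemma 18 for length $k$. Splitting $S_n$ into $j$ blocks of length $k$ and $r$ further factors gives
$$\mathbb E\ln\|S_n\|\le r\kappa+\ln\operatorname{cond}(U)+j\big(k\lambda+O(C\sqrt k)\big)\le n\lambda+2\kappa dk+O(Cn/\sqrt k).$$
Both error terms are $O(Cn^{2/3})$. ∎

## 5 Applications of the convergence bound

### 5.1 Computing the Lyapunov exponent

**Theorem 2 (restated).** *For a rational system of invertible matrices, a number in $\lambda\pm\varepsilon$ can be found with probability at least $2/3$, in time polynomial in the input length, $1/\varepsilon$ and $1/\min_i\mu_i$.*

*Proof.* Let $\alpha=\min\{\frac12,\min_i\mu_i\}$. By inverting the matrices, we find a polynomially bounded integer $\kappa\ge1$ for which the system is $(\kappa,\alpha)$-bounded. Let $F=\frac1n\ln\|S_n\|_F$. Since $\|B\|\le\|B\|_F\le\sqrt d\,\|B\|$, Theorem 3 gives $|\mathbb EF-\lambda|\le\varepsilon/2$ for a suitable $n=O(C^3/\varepsilon^3)$. We also have $|F|\le\kappa+1$. By Chebyshev's inequality, the mean of $O(\kappa^2/\varepsilon^2)$ independent copies of $F$ is within $\varepsilon/4$ of $\mathbb EF$ with probability at least $3/4$. Each copy requires one product of $n$ rational matrices, whose entries have polynomial bit length. ∎

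### 5.2 A modulus of continuity

**Theorem 4 (restated).** *If two $(\kappa,\alpha)$-bounded systems satisfy $\max_i\|A_i-A'_i\|\le\delta$ and $\sum_i|\mu_i-\mu_i'|\le\delta$ for some $0<\delta\le\frac12$, then their corresponding Lyapunov exponents differ by $O_{d,\kappa,\alpha}(1/\sqrt{\ln(1/\delta)})$.*

*Proof.* We begin with the top exponents. Let $n=\lfloor\ln(1/\delta)/(2\kappa d+2)\rfloor$. If $n=0$, the trivial bound $|\lambda-\lambda'|\le2\kappa$ suffices. Otherwise, take $U$ from Lemma 18 for the first system. Every word $w$ of length $n$ satisfies $\|A_w-A'_w\|\le n\delta e^{\kappa n}$ and $\|UA_wU^{-1}\|\ge e^{-\kappa n}$. Hence
$$\ln\|UA'_wU^{-1}\|\le\ln\|UA_wU^{-1}\|+n\delta e^{2\kappa dn}\le\ln\|UA_wU^{-1}\|+1.$$
The two distributions on words of length $n$ are at $\ell_1$-distance at most $n\delta$, and these logarithms have absolute value at most $2\kappa dn$. Changing the distribution therefore changes their expectation by at most $2\kappa dn^2\delta\le1$. By Lemma 5(i),
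$$n\lambda'\le\mathbb E\ln\|US'_nU^{-1}\|\le n\lambda+O(C\sqrt n)+2.$$
By symmetry, $|\lambda-\lambda'|=O(C/\sqrt n)$, as required.

The sum of the $k$ largest Lyapunov exponents is the top exponent of the system of exterior powers $\wedge^kA_i$. The two systems of exterior powers are $(k\kappa,\alpha)$-bounded, and their matrices differ by at most $ke^{k\kappa}\delta$. Applying the bound above for each $k\le d$ and taking differences completes the proof. ∎
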